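\documentclass[12pt]{amsart}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cl}{\mathcal C}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\cat}{cat}

\begin{document}

\title[]{Minimal functions with isolated critical points on homotopy
equivalent closed manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Crit M$ be the least number of critical points of a smooth
function on a closed connected $n$-manifold. We prove that
$\max\{\Crit M,7\}$ is a homotopy invariant, and that for
$\Crit M\ge7$ the minimum is attained by a function with conical
critical points. The number 7 can be replaced by 6 if $n\ne6$, and by 4
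if $M$ is simply connected and $n\ge7$.
\end{abstract}

\maketitle

Let $M$ be a closed connected smooth $n$-manifold and $\Crit M$ the
least number of critical points of a $C^\infty$ function on $M$. The
Lusternik--Schnirelmann theorem says that $\Crit M\ge\cat M+1$, where
the category of a point is 0.

On a surface, an isolated critical point other than an extremum is
topologically conjugate to $\mathrm{Re}\,z^k$, and the minimal functions
can be classified (Prishlyak [9]). We call a critical point in any
dimension \emph{conical} if in some chart centered at it
$$f(x)=f(0)+e^{1-1/|x|}\,h(x/|x|),$$
where $h$ is a smooth function on $S^{n-1}$ with regular value $0$. Such
a germ is conjugate to the homogeneous function $|x|h(x/|x|)$, and
$h=\cos k\theta$ gives the type of $\mathrm{Re}\,z^k$. Conical points
are cone-like in the sense of King [5]. For $n\ge4$ there are isolated
critical points that are not cone-like (Takens [12]). Denote by
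$\Crit_cM$ the least number of critical points of a function having only
conical ones.

Two basic questions about $\Crit M$ arise. First, is it a homotopy
invariant, as the category is? This is listed as open by Kundu and
Rudyak [7]. Second, can the wild critical points be avoided in a minimal
function? Funar [3] conjectured, for maps of manifolds in general, that
cone-like points suffice. Sadykov and Trunov [10] conjectured that for
$n\ne4,5$ the number $\Crit M$ equals the least number of balls in a
filling of $M$ in the sense of Takens and Singhof. For $n\ge6$ they
proved this with $\Crit M$ replaced by the minimum over a class of
functions that includes those with cone-like points.

Earlier cases of homotopy invariance come from an exact computation of
$\Crit M$: in dimension at most three, or when the homology or the
category is suitably related to the dimension and the connectivity
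(Takens [13], Singhof [11]; see [7]). Cornea [2] related critical points
to cone decompositions for 2-connected manifolds with boundary whose
homotopy dimension is at most half their dimension.

Our aim is to answer both questions for all manifolds, apart from a few
small values of $\Crit M$. Put
$$k_0(M)=\begin{cases}
4&\text{if $n\ge7$ and $\pi_1M=1$},\\
7&\text{if $n=6$},\\
6&\text{otherwise.}\end{cases}$$
We prove (Theorem \ref{main}) that homotopy equivalent manifolds $M$ and
$M'$ satisfy
$$\Crit_cM'\le\max\{\Crit M,\ k_0(M)\}.$$
Thus $\max\{\Crit M,k_0\}$ depends only on the homotopy type, and
$\Crit_cM=\Crit M$ whenever $\Crit M\ge k_0$. We do not settle the two
questions below this threshold. We show, however, that for $n\ge6$ the
number $\Crit M$ never depends on the smooth structure.

Section 1 contains the local result: the Morse points into which an
isolated critical point splits can be assembled into a conical point,
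once those of extreme index are removed and some trivial handles are
added. The method adapts the construction of a boundary for an open
manifold by Browder, Levine and Livesay [1]. The added handles are a
geometric counterpart of the wedge summands used by Takens [14] to
compare category with strong category. In Section 2 all the extra
handles are absorbed by other critical levels, and the resulting
decomposition is carried to $M'$ by Wall's surgery theory [15].
Section 3 gives examples.

\section{Local replacement of an isolated critical point by a conical
one.}

Manifolds are smooth, corners are rounded when necessary, and homology
has integer coefficients. We use handle theory as in [8] and [15]. Let
$W$ be a compact $n$-dimensional cobordism with closed lower and upper
ends $V_-$ and $V_+$.

\begin{defn}
A \emph{block} in $W$ is a compact $n$-submanifold $P$ with
$\partial P=A\cup(\Sigma\times I)\cup A^+$, where $A=P\cap V_-$ is its
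\emph{base}, $A^+=P\cap V_+$ is its \emph{top} and $\Sigma=\partial A$.
We say that $W$ is \emph{supported} on $P$ if the closure of
$W\setminus P$ is a product $B\times I$ extending $\Sigma\times I$. A
\emph{cone} is a cobordism supported on a block diffeomorphic to $D^n$.

A compact $(n-1)$-manifold $A$ is \emph{thin} if $\partial A\to A$ is
bijective on $\pi_0$ and on $\pi_1$ of each component. A \emph{thin
cone} is a cone with connected ends whose disc has a thin base.
\end{defn}

Thinness will be used only for $n\ge7$. By van Kampen's theorem, the
removal of a thin submanifold from an $(n-1)$-manifold changes neither
$\pi_0$ nor $\pi_1$. A thin manifold remains thin when handles of index
$\le n-4$ are attached to it, since the dual handles have index $\ge3$.
In particular, the base $S^{\lambda-1}\times D^{n-\lambda}$ of an
$n$-dimensional handle of index $1\le\lambda\le n-3$ is thin.

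Parts (a) and (b) of the next lemma are versions of the constructions of
Takens [13].

\begin{lem}\label{cone}
{\rm(a)} A connected cobordism supported on finitely many disjoint discs
is a cone. If their bases are thin, the new base is thin.

{\rm(b)} A cone carries a function, constant and regular on the ends,
with a single critical point, and this point is conical.

{\rm(c)} A thin cone remains a thin cone when disjoint handles are
attached inside balls in its ends, provided that their indices, counted
from the lower end, lie in $[2,n-3]$.
\end{lem}

\begin{proof}
(a) If there are at least two discs, some component of $B$ meets two of
them. Join these by an arc in $B$, and add to the support the product of
a neighborhood of the arc with $I$. Two discs become one, and the base
acquires a 1-handle. Repeat. If there is no disc, use
$D^{n-1}\times I$.

(b) Identify $\partial P$ with $S^{n-1}$. Choose $h$ equal to the
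projection onto $[-\frac12,\frac12]$ on $\Sigma\times I$, regular there,
less than $-\frac12$ inside $A$ and greater than $\frac12$ inside $A^+$.
The smooth function $F(x)=e^{1-1/|x|}h(x/|x|)$ has no critical point
except $0$. The star-shaped set $\{|x|\le1,\ |F|\le\frac12\}$ is a disc
with the same decomposition of the boundary as $P$. Identify it with $P$
and extend $F$ by the projection on $B\times I$.

(c) Move the balls into the product part by isotopies of the ends, and
apply (a).
\end{proof}

A link of spheres in a connected manifold is \emph{trivial} if it is
isotopic to a union of standard spheres in disjoint balls. Handles
attached along such a link with the standard framings are called
trivial.

\begin{lem}\label{link}
Let $V$ be a closed connected manifold. If a link of spheres of the same
dimension and of codimension at least $3$ in $V\times0$ bounds disjoint
discs in $V\times[0,\infty)$, then it is trivial.
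\end{lem}

\begin{proof}
Puncture the discs and join the punctures by disjoint tubes to a high
level $V\times t$. This gives a concordance to a trivial link. By
Hudson's theorem [4], concordant smooth embeddings of a closed manifold
in codimension at least 3 are ambient isotopic.
\end{proof}

A set is \emph{saturated} if it is a union of trajectories. The next
property of the classical cylindrical neighborhoods (see [10]) is all
that we need to know about a wild critical point.

\begin{lem}\label{nbhd}
Let $p$ be the only critical point of $f$ in a compact layer
$L=f^{-1}[a,b]$, where $a<f(p)<b$. Every open neighborhood $O$ of $p$ in
$L$ that is saturated for the gradient flow contains another such
neighborhood which is contractible in $O$.
\end{lem}

\begin{proof}
Take two concentric balls $D'\subset D\subset O$ around $p$. Between
their boundaries the gradient is bounded away from zero. Hence $f$
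changes by more than some $2\delta>0$ along any arc of a trajectory
joining $D'$ with $\partial D$. Let $U\subset D'$ be an open
neighborhood of $p$ on which $|f-f(p)|<\delta$. The saturation of $U$
deforms along the trajectories onto its part where $|f-f(p)|\le\delta$,
and this part lies in $D$.
\end{proof}

For the rest of the section $n\ge7$, and $W$ carries a Morse function
with a Morse--Smale gradient-like field. An inclusion $Y\subset Y'$ is
\emph{$m$-trivial} if every map of a finite complex of dimension $\le m$
to $Y$ is homotopic to a constant in $Y'$.

\begin{defn}
A set $\Cl$ of critical points is a \emph{small cluster} if there are
open saturated sets
$$\Cl\subset\Omega_0\subset\Omega_1\subset\dots\subset\Omega_{2n}
\subset W$$
such that each inclusion $\Omega_j\subset\Omega_{j+1}$ is
$(n-5)$-trivial, and no trajectory in $\Omega_{2n}$, constant or not,
has a limit at a critical point outside $\Cl$.
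\end{defn}

Let $\widehat K$ be the union of the ascending and descending manifolds
of the points of $\Cl$, and put $K=\widehat K\cap V_-$. Both sets are
compact. A compact manifold neighborhood $A$ of $K$ in
$\Omega_j\cap V_-$ determines a block $P(A)\subset\Omega_j$, consisting
of $\widehat K$ and the trajectories starting in $A$. It is obtained
from $A\times I$ by attaching the handles of $\Cl$. If $A'=A\cup C$ is a
larger base, then $P(A')=P(A)\cup(C\times I)$. These blocks exhaust
$\Omega_j$. Applying compactness to a null-homotopy of the
$(n-5)$-skeleton, we obtain:

\smallskip
$(*)$ \emph{every such block in $\Omega_j$ is contained
$(n-5)$-trivially in a connected block in $\Omega_{j+1}$.}

\begin{lem}\label{first}
Let the indices of a nonempty small cluster all lie in $[1,n-4]$ or all
lie in $[2,n-3]$. Then there is a block $P=P(A)\subset\Omega_0$ with $A$
thin and $H^j(P)=0$ for $j\ge n-4$.
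\end{lem}

\begin{proof}
Let $S$ consist of $\Cl$ and the trajectories joining its points. It is
compact and is a finite union of submanifolds of dimension $\le n-5$.
The forward flow maps the union of the descending manifolds into itself,
and the intersection of the images is $S$. So this union has the \v Cech
cohomology of $S$. The same holds for the ascending manifolds, and the
Mayer--Vietoris sequence gives $\check H^j(\widehat K)=0$ for
$j\ge n-4$.

Any base $A\subset\Omega_0$ is orientable, because its loops are
contractible in $W$. As $P\setminus\widehat K=(A\setminus K)\times I$,
Poincar\'e duality gives surjections
\begin{equation}\label{dual}
H_{n-1-j}(A\setminus K,\Sigma)\cong\check H^j(P,\widehat K)
\longrightarrow H^j(P),\qquad j\ge n-4 .
\end{equation}

The set $K$ is the union of the traces of the descending manifolds,
which have codimension $\ge3$ in $V_-$. A trace of codimension 3 occurs
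only in the case $[2,n-3]$. It is then a sphere with submanifolds of
codimension $\ge2$ removed, so it is connected.

Start with any $A$ and decompose it into handles on its boundary. Move
the cores of the handles of index $\le2$ off $K$ by general position,
and remove a narrow neighborhood of them. Now $(A,\Sigma)$ is
2-connected; in particular $A$ is thin. Here and below this is
understood componentwise. By transversality,
$\pi_2(A\setminus K,\Sigma)$ is generated over $\pi_1$ by finitely many
elements, namely one meridian sphere for each trace of codimension 3.
Represent them by disjoint embedded 2-discs in $A\setminus K$ and remove
neighborhoods of these discs from $A$. Their boundaries are contractible
in $\Sigma$, so the fundamental groups do not change. By excision in the
universal covers, the new pair $(A\setminus K,\Sigma)$ is 2-connected.

By \eqref{dual}, $H^j(P)=0$ for $j\ge n-3$. By the Hurewicz theorem, a
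finite set of generators of $H^{n-4}(P)$ comes from maps
$(D^3,S^2)\to(A\setminus K,\Sigma)$. These can be made disjoint
embeddings. For $n\ge8$ this is general position; for $n=7$ the double
points are piped off the boundary, which is possible since the pair is
1-connected. Remove neighborhoods of these discs too. Their codimension
is at least 3, so the new base is thin. For the new block $P'$ the
groups $H^*(P,P')$ are concentrated in degree $n-4$ and map onto
$H^{n-4}(P)$. Hence $H^j(P')=0$ for $j\ge n-4$.
\end{proof}

\begin{thm}\label{local}
Let $W$ have connected ends, $n\ge7$, and let $\Cl$ be a small cluster
whose indices all lie in $[1,n-4]$ or all lie in $[2,n-3]$. Suppose that
the other critical points have indices in $[1,n-3]$ and that no two of
them are joined by a trajectory. Then $W$ becomes a thin cone after
finitely many trivial handles with indices in $[2,n-4]$ are attached to
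its upper end.
\end{thm}

\begin{proof}
It is enough to turn a block $P=P(A)$ with thin base into a disc by
attaching to its top handles that are trivial in the current upper end
$V_+$. Indeed, the other critical points give narrow handles disjoint
from $P$ and from each other, and Lemma \ref{cone}(a) applies. This also
covers the case $\Cl=\emptyset$.

Handles already attached will be regarded as part of $P$ and of all
larger blocks. If their indices exceed $m$, the inclusions in $(*)$
remain $m$-trivial, by cellular approximation. We shall use $(*)$ fewer
than $2n$ times. Every block is built on its top by handles of index
$\ge3$, so
\begin{equation}\label{top}
(P,A^+)\ \text{is 2-connected.}
\end{equation}

By descending induction on $m=n-5,\dots,2$ we arrange the following.

\smallskip
$(\mathrm H_m)$ \emph{$P$ is connected, $A$ is thin, $H_j(P)=0$ for
$j>m$, $H_m(P)$ is free, and the trivial handles attached so far have
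indices in $[m+2,n-4]$.}

\smallskip
For $m=n-5$ take the block of Lemma \ref{first}. To make it connected,
take $A'$ from $(*)$ and add to $A$ the handles of index 0 and 1 of a
decomposition of $A'$ on $A$. Now suppose that $(\mathrm H_m)$ holds and
$m\ge3$.

\smallskip
1) \emph{We make $H_{m-1}(P)$ free.} Choose $P'=P(A')$ by $(*)$, and
decompose $A'$ into handles on $A$, ordered by index. The cycles form a
direct summand of the chain group $C_m(A',A)$, and this group splits
according to the components of $A'$. After handle slides in each
component, some of the $m$-handles form a basis of the cycles. Add to
$A$ these $m$-handles and all handles of smaller index. We obtain a
block $P_1$ with thin base.

The maps $H_m(P_1,P)\to H_m(P',P)\to H_{m-1}(P)$ are onto. Therefore
$H_{m-1}(P_1)$ embeds in $H_{m-1}(P_1,P)$. The latter group is the group
of $(m-1)$-cycles, so it is free. The exact sequence of the pair also
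shows that $(\mathrm H_m)$ is preserved. Rename $P_1$ as $P$.

\smallskip
2) \emph{We kill $H_m(P)$.} Choose a new $P'=P(A')$ by $(*)$. Let $A_1$
be the union of $A$ and all handles of $A'$ of index $\le m-1$, and put
$P_1=P(A_1)$. Then $A_1$ is thin, $H_j(P_1)=H_j(P)$ for $j\ge m$, and
$H_{m-1}(P_1)$ is free. Since $m\ge3$, by \eqref{top} the spaces
$P_1,P',A_1^+,A'^+$ have the same fundamental group $G$.

The inclusion $P\subset P'$ is $m$-trivial. So it lifts to the universal
cover, and the lift is zero on $H_m$. Hence a basis of $H_m(P_1)$ is
obtained by projecting the boundaries of some classes
$$z_1,\dots,z_r\in H_{m+1}(\widetilde P',\widetilde P_1)
\cong H_{m+1}(\widetilde{A'^+},\widetilde{A_1^+}).$$

The $n$-manifold $E=A'^+\times I$ is built on $A_1^+\times0$ by handles
of index $\ge m$. Create in $E$ another $r$ cancelling pairs of indices
$m+1,m+2$. Slide the new $(m+1)$-handles over the old ones until they
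represent the cycles $z_i$. Their attaching spheres then have zero
intersection numbers in $\Z[G]$ with the belt spheres of the
$m$-handles. Both kinds of spheres have codimension at least 3 in the
level, so the Whitney trick makes them disjoint.

The cores of the new handles are now disjoint discs in
$E\subset V_+\times I$. Their boundaries lie in $A_1^+\times0$ and
represent a basis of $H_m(P_1)$. By Lemma \ref{link} these boundaries
form a trivial link in $V_+$. Attach trivial $(m+1)$-handles to $P_1$
along this link. This kills $H_m$ and leaves the other homology groups
unchanged, so $(\mathrm H_{m-1})$ holds.

\smallskip
We have arrived at $(\mathrm H_2)$. It remains to remove $\pi_1P$ and
$H_2(P)$.

\smallskip
3) \emph{We make $\pi_1P$ free.} Take $P'=P\cup(C\times I)$ from $(*)$.
Span finitely many loops generating $\pi_1P$ by singular discs in $P'$
transverse to $\Sigma\times I$. The preimage of $C\times I$ in these
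discs is a compact planar surface $F$. Project it to $C$, perturb the
projection to an embedding $(F,\partial F)\to(C,\Sigma)$, and add a
neighborhood of $F$ to $A$. Only handles of index $\le2$ are added, so
$(\mathrm H_2)$ is preserved.

The new block is homotopy equivalent to $P\cup_{\partial F}F$, and
$\pi_1P$ dies in it. Its fundamental group is therefore
$\pi_1(F/\partial F)$. This group is free, since $F/\partial F$ has the
homotopy type of a wedge of circles and 2-spheres. Rename the new block
as $P$.

\smallskip
4) \emph{We kill $\pi_1P$ and $H_2(P)$.} As $\pi_1P$ is free, $H_2(P)$
consists of spherical classes. By \eqref{top}, bases of $\pi_1P$ and
$H_2(P)$ are represented by circles and 2-spheres in $A^+$. Take
connected blocks $P\subset P'\subset P''$ with 2-trivial inclusions. By
\eqref{top} the circles are contractible in $A'^+$.

Each of the spheres $s$ is the boundary of an element of
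$\pi_3(P',A'^+)$. This group is generated over $\pi_1P'$ by the 3-cells
of $(P,A^+)$. Since $\pi_1P'$ dies in $P''$, the image of our element in
$\pi_3(P'',A''^+)$ is an integral combination of these cells. Thus it is
the image of some $z\in\pi_3(P,A^+)$. The sphere $s-\partial z$
represents the same class as $s$ in $P$ and is contractible in $A''^+$.

So we may assume that all the circles and spheres are contractible in
$V_+$. As $\dim V_+\ge6$, general position makes them a trivial link.
Attach trivial handles of indices 2 and 3 along it. The block $P$
becomes contractible. By \eqref{top} its top is simply connected, and
then so is $\partial P$, because the base is thin. By the $h$-cobordism
theorem $P$ is a disc.
\end{proof}

\section{Global construction of minimal functions on a closed manifold.}

\subsection{Distribution of the critical points among the levels.}

Let $n\ge7$, and let $f$ have at most $k=c+1\ge k_0(M)$ critical points.
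To each $i=0,\dots,c$ we assign an interval $J_i=[a_i,b_i]$ of indices.
If $M$ is not simply connected, then $c\ge5$ and we take
\begin{gather*}
J_0=\{0\},\quad J_1=[1,n-4],\quad J_2=[2,n-3],\\
J_i=[3,n-2]\ \ (3\le i\le c-2),\quad J_{c-1}=[4,n-1],\quad J_c=\{n\}.
\end{gather*}
If $M$ is simply connected, then $c\ge3$ and we take
\begin{gather*}
J_0=[0,1],\quad J_1=[2,n-3],\quad J_i=[3,n-3]\ \ (2\le i\le c-2),\\
J_{c-1}=[3,n-2],\quad J_c=[n-1,n].
\end{gather*}
Put $q=2$ in the first case and $q=1$ in the second.

\begin{prop}\label{levels}
There is a decomposition $M=W_0\cup\dots\cup W_c$ along connected
hypersurfaces $V_i=W_i\cap W_{i+1}$ with the following properties.
Theorem \ref{local} applies to $W_1,\dots,W_q$, and to
$W_{q+1},\dots,W_{c-1}$ turned upside down. If $\pi_1M\ne1$, then $W_0$
and $W_c$ are discs. If $\pi_1M=1$, they are discs with $1$-handles, and
$V_1,V_{c-2}$ are simply connected.
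\end{prop}

\begin{proof}
We may assume that the critical values of $f$ are distinct integers,
with $\min f=0$ and $\max f=c$. Put $L_i=f^{-1}[i-\frac12,i+\frac12]$.

The sets $\{f\le t\}$, $0<t\le\frac12$, differ by collars and form a
basis of neighborhoods of the minimum $p_0$. An inclusion of a small one
in $L_0$ factors through a ball. Hence $L_0$ is contractible and
$\partial L_0\simeq L_0\setminus p_0$ is simply connected, so $L_0$ is a
disc. The same is true of $L_c$. Thus we can make these two extrema
nondegenerate.

In each other layer $L_i$ that contains a critical point, Lemma
\ref{nbhd} gives open saturated neighborhoods
$O_0\subset\dots\subset O_{2n}$ of it, each contractible in the next.
Perturb the function and its gradient inside the sets $O_0$, obtaining a
Morse function and a Morse--Smale gradient-like field on $M$. The sets
$O_j$ remain saturated. For a critical point $x$ let $\lambda(x)$ be its
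index and $i(x)$ the number of its layer.

Among the numbers $\ell$ with $\lambda(x)\in J_\ell$, let $\ell(x)$ be
the nearest to $i(x)$. Since $a_i$ and $b_i$ are nondecreasing,
$\ell(x)$ is a nondecreasing function of both $i(x)$ and $\lambda(x)$.
So $\ell$ does not decrease along trajectories. If $\pi_1M\ne1$, we make
one correction. Choose points of index 1 that join the minima into a
tree, and give them $\ell=0$. Dually, give $\ell=c$ to points of index
$n-1$ that join the maxima into a tree. Monotonicity is preserved.

Call $x$ \emph{lowered} if $\ell(x)<i(x)$ and \emph{raised} if
$\ell(x)>i(x)$. Inspection of the intervals shows that lowered points
have index $\le3$ and raised points have index $\ge n-3$. Moreover, for
$0<\ell(x)<c$ a lowered point has index $a_{\ell(x)}$ and a raised point
has index $b_{\ell(x)}$.

By the rearrangement theorem [8, Theorem 4.1], the same field is
gradient-like for a Morse function $g$ with $|g(x)-\ell(x)|<\frac14$ at
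all critical points. Put $W_i=g^{-1}[i-\frac12,i+\frac12]$. The
assertions about $W_0$, $W_c$ and the $V_i$ follow from the indices: a
surgery of index between $1$ and $n-3$ preserves connectedness, and a
level with all indices $\le n-3$ below it and all indices $\ge3$ above
it has the fundamental group of $M$.

Fix $0<i<c$. Suppose that a trajectory in $W_i$ goes from $x$ up to $y$.
Then $y$ is not lowered, since $\lambda(y)>\lambda(x)\ge a_i$. Hence $x$
is not lowered, since $i(x)\le i(y)$. Dually, neither point is raised.
So the lowered and raised points of $W_i$ are joined to no other
critical point of $W_i$. It remains to prove that
$\Cl=\{x:\ell(x)=i(x)=i\}$, if nonempty, is a small cluster.

Delete from $O_j\subset L_i$ all trajectories of $M$ that miss $W_i$ or
have a limit at a lowered or raised point of $W_i$. What remains is an
open set $O_j^*$. Let $\Omega_j$ be the intersection of its saturation
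in $M$ with $W_i$. Then $\Cl\subset\Omega_0$. Both $O_j^*$ and
$\Omega_j$ are deformation retracts of this saturation along the flow,
compatibly with the inclusions.

A trajectory that meets $L_i$ goes from some $x$ to some $y$ with
$i(x)\le i\le i(y)$. If it is deleted, then $y$ is lowered or $x$ is
raised. So the deleted set lies in the union of the descending manifolds
of lowered points and the ascending manifolds of raised points. These
have dimension $\le3$. A null-homotopy in $O_{j+1}$ of an
$(n-5)$-complex in $O_j^*$ can be moved off them, since $(n-4)+3<n$.
Thus $O_j^*\subset O_{j+1}^*$ is $(n-5)$-trivial, and so is
$\Omega_j\subset\Omega_{j+1}$.
\end{proof}

\subsection{Decomposition into thin cones.}

\begin{defn}
A compact $n$-manifold \emph{has length $a$} if it can be obtained from
$D^n$ by attaching $a$ thin cones in succession.
\end{defn}

For such a manifold $N$,
\begin{equation}\label{pipi}
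\pi_1\partial N\cong\pi_1N .
\end{equation}
Indeed, in a thin cone the top $A^+$ is the complement of a thin
submanifold of a sphere, so it is simply connected. Hence
$V_+=B\cup_\Sigma A^+$ and $W\simeq B\cup_\Sigma P$ have the same
fundamental group, and \eqref{pipi} follows by induction.

\begin{thm}\label{decomp}
If $n\ge7$ and $k\ge\max\{\Crit M,k_0(M)\}$, then $M$ is the union along
the boundary of manifolds $M_-$ and $M_+$ of lengths $a,b\ge1$ with
$a+b=k-2$.
\end{thm}

\begin{proof}
Take the decomposition of Proposition \ref{levels}. By Theorem
\ref{local}, each $W_i$ with $0<i<c$ needs some trivial handles to
become a thin cone. They are to be attached to its upper end if
$i\le q$, and to its lower end if $i>q$.

For each such handle, of index $\lambda\in[2,n-4]$, create a cancelling
pair of indices $\lambda,\lambda+1$ in a collar of that end. Use
disjoint balls for different pairs. Give the first handle to $W_i$ and
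the second to the adjacent cobordism, which is neither $W_0$ nor $W_c$.
The second handle is attached to this cobordism inside a ball, and its
index lies in $[3,n-3]$ when counted in either direction. By Lemma
\ref{cone}(c), $W_1,\dots,W_q$ are now thin cones, and so are
$W_{q+1},\dots,W_{c-1}$ turned upside down. If $\pi_1M\ne1$, the proof
is finished.

If $\pi_1M=1$, we must still remove the 1-handles of $W_0$ and $W_c$.
The levels $V_1,V_{c-2}$ have remained simply connected. Choose disjoint
circles in $V_0$ in cancelling position with the 1-handles of $W_0$. As
the base of $W_1$ is thin, they can be isotoped into the product part of
$W_1$. Their copies in $V_1$ form a trivial link. Create cancelling
pairs of indices $2,3$ whose 2-handles are attached along this link.
Give the 3-handles to $W_2$, using Lemma \ref{cone}(c). Move the
2-handles down through the product part and give them to $W_0$, which
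becomes a disc. The new $W_1$ is supported on the same disc as before.
Treat $W_c$ in the same way.
\end{proof}

\subsection{Realization on a homotopy equivalent manifold.}

We use Wall's $\pi$--$\pi$ theorem [15, Theorem 3.3] in the following
form. Let $N$ be a compact connected manifold of dimension $\ge6$ with
$\partial N=A\cup B$, where $B$ is connected and
$\pi_1B\cong\pi_1N$. A degree one normal map to $(N;A,B)$ that is a
(simple) homotopy equivalence over $(A,\partial A)$ is normally bordant,
relative to $A$, to a (simple) homotopy equivalence of triads. For
$A=\emptyset$ it follows that the source of a simple homotopy
equivalence to $(N,\partial N)$ is determined up to diffeomorphism by
the normal invariant in $[N,G/O]$; see [15, Chapter 10].

\begin{lem}\label{length}
Let $N$ have length $a$, $n\ge7$, and let
$(N',\partial N')\to(N,\partial N)$ be a simple homotopy equivalence of
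compact manifolds. Then $N'$ has length $a$.
\end{lem}

\begin{proof}
For $a=0$ this is the $h$-cobordism theorem. Otherwise write
$N=N_0\cup_AP$, where $N_0$ has length $a-1$, $P$ is a disc and $A$ is
thin. As $P$ is contractible, the normal invariant of the given
equivalence is represented by a normal map that is a diffeomorphism over
a neighborhood of $P$.

Write $\partial N_0=A\cup B$. By thinness and \eqref{pipi}, $B$ is
connected and $\pi_1B\cong\pi_1N_0$. The $\pi$--$\pi$ theorem changes
the normal map over $N_0$, relative to $A$, to a simple homotopy
equivalence $(N_0';A,B')\to(N_0;A,B)$. By induction $N_0'$ has length
$a-1$, so $N_0'\cup_AP$ has length $a$. This manifold maps to
$(N,\partial N)$ by a simple homotopy equivalence with the given normal
invariant. Hence it is diffeomorphic to $N'$.
\end{proof}

\begin{thm}\label{main}
Let $M$ and $M'$ be homotopy equivalent closed connected smooth
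manifolds. Then $M'$ carries a smooth function with at most
$\max\{\Crit M,k_0(M)\}$ critical points, all of them conical.
\end{thm}

\begin{proof}
Put $k=\max\{\Crit M,k_0(M)\}$. If $n\le6$, then $k\ge n+1$. In this
case take a self-indexing Morse function on $M'$ with one minimum and
one maximum, and apply Lemma \ref{cone}(a),(b) to the handles of each
intermediate index. On the two extreme discs use the conical model with
constant $h$.

Let $n\ge7$, and write $M=M_-\cup_VM_+$ as in Theorem \ref{decomp}. By
\eqref{pipi}, the spaces $V$, $M_\pm$ and $M$ have the same fundamental
group.

We first split $M'$, following [15, Theorem 12.1]. Make the equivalence
$M'\to M$ transverse to $V$. The normal map over $(M_-,V)$ is normally
bordant to a simple homotopy equivalence from a pair
$(N_-,\partial N_-)$. Glue this bordism to the top of $M'\times I$. We
get a normal map to $M\times I$ which is a homotopy equivalence over
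$M\times0$ and $M_-\times1$. Apply the $\pi$--$\pi$ theorem relative to
these two parts, with $B=M_+\times1$. The result is an $h$-cobordism
from $M'$ to a manifold $N_-\cup N$, where
$(N,\partial N)\simeq(M_+,V)$.

Since $\pi_1N\cong\pi_1M$, an $h$-cobordism on $N_-\cup N$ with the same
torsion can be built so as to be a product over $N_-$. The torsion
determines the $h$-cobordism. Therefore $M'=N_-\cup N'$, where $N'$ is
$h$-cobordant to $N$ relative to the boundary, and so
$(N',\partial N')\simeq(M_+,V)$.

Cut a collar of $\partial N'$ into two mutually inverse $h$-cobordisms
with suitable torsion. This gives $N'=H\cup N_+$, where $H$ is an
$h$-cobordism and the equivalence $N_+\to M_+$ is simple. By the duality
formula for torsion and \eqref{pipi}, it is simple on the boundary as
well. Thus
$$M'=N_-\cup H\cup N_+,$$
and by Lemma \ref{length} the manifolds $N_-,N_+$ have lengths $a,b$.

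It remains to absorb $H$. It has a decomposition on $\partial N_-$ with
handles of indices 2 and 3 only. The attaching circles of the 2-handles
in $\partial N_-$ bound disjoint discs in $H$. So do the belt spheres of
the 3-handles, which have codimension 3 in $\partial N_+$. Being
invertible, $H$ embeds in a collar on either of its ends. Hence both
links are trivial by Lemma \ref{link}, and in particular lie in balls.
Give the 2-handles to the last cone of $N_-$. Give the 3-handles, as
handles of index $n-3$, to the last cone of $N_+$. By Lemma
\ref{cone}(c), $M'$ now consists of two discs and $a+b=k-2$ cones, and
Lemma \ref{cone}(b) gives the function.
\end{proof}

\begin{cor}\label{inv}
The number $\max\{\Crit M,k_0(M)\}$ is a homotopy invariant. If
$\Crit M>k_0(M)$ or $\cat M+1\ge k_0(M)$, then $\Crit M'=\Crit M$ for
every closed smooth manifold $M'$ homotopy equivalent to $M$.
\end{cor}

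\begin{proof}
Apply the theorem in both directions, and use the homotopy invariance of
the category.
\end{proof}

\begin{cor}\label{fill}
If $\Crit M\ge k_0(M)$, then $\Crit_cM=\Crit M$. If also $n\ge6$, this
number is the least number of balls in a Singhof--Takens filling of $M$.
\end{cor}

\begin{proof}
Take $M'=M$. Sadykov and Trunov [10] proved that for $n\ge6$ the least
number of balls in a filling equals the least number of critical points
among functions whose critical points have cylindrical ball
neighborhoods, and that cone-like points have such neighborhoods. So
this number lies between $\Crit M$ and $\Crit_cM$.
\end{proof}

\subsection{Change of the smooth structure.}

For homeomorphic manifolds no threshold is needed.

\begin{prop}
Homeomorphic closed connected smooth manifolds of dimension $n\ge6$ have
the same number $\Crit$.
\end{prop}

\begin{proof}
We use the relative forms of three theorems of Kirby and Siebenmann
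[6, Essay I, \S\S4, 5] on a topological manifold $Y$ of dimension
$\ge5$. A concordance of smooth structures near a closed subset extends
over $Y$. A smooth structure on $Y\times\mathbb R$ is concordant to a
product structure. A concordance on $Y\times I$ is diffeomorphic to a
product. We also use that all smooth structures on $\mathbb R^n$ are
concordant.

Let $f$ be a minimal function for a smooth structure $\Theta$ on $M$,
with distinct critical values $y_i$. By the proof of Lemma \ref{nbhd},
for small $\delta$ the layers $f^{-1}[y_i-\delta,y_i+\delta]$ are
supported on saturated blocks $P_i$ lying in disjoint balls. Any other
smooth structure can be changed by a concordance so that it agrees with
$\Theta$ near the $P_i$. By a further concordance, fixed near the $P_i$,
it becomes a product near the levels $f=y_i\pm\delta$.

The blocks and these levels cut the rest of $M$ into topological
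products $Y\times I$ with $\dim Y\ge5$. On each of them the new
structure is a concordance, constant near $\partial Y\times I$. Hence it
is diffeomorphic to a smooth product, relative to a neighborhood of
$\partial Y\times I$. Keep $f$ on the $P_i$ and use the projections of
these products elsewhere. The new function has the same critical points.
Exchanging the two structures completes the proof.
\end{proof}

\section{Examples}

The cup-length is a lower bound for the category. So Corollaries
\ref{inv} and \ref{fill} apply to every manifold of dimension $n\ne6$
with a nonzero product of five cohomology classes of positive degree.
For instance, let $X$ be any closed connected manifold of dimension at
least 3. Then all manifolds homotopy equivalent to $X\times T^4$ have
the same number $\Crit$, and each of them has a minimal function with
conical points. The value of this number need not be known.

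For simply connected manifolds of dimension $n\ge7$, a nonzero product
of three classes is enough. This includes all closed simply connected
symplectic manifolds of dimension at least 8.

Theorem \ref{main} also transfers exact values. Let
$M=S^{d_1}\times\dots\times S^{d_r}$. The sum of the height functions is
a Morse function with $r+1$ critical values. The layer around a critical
value is the preimage of a convex subset of the cube $[-1,1]^r$
containing a vertex, so it is connected. Lemma \ref{cone} gives
$\Crit M\le r+1$, and the cup-length of $M$ is $r$. Consequently every
smooth closed manifold $M'$ homotopy equivalent to $M$ satisfies
$$\Crit M'=\Crit_cM'=r+1$$
in each of the following cases, however different the numbers $d_i$ are.

\medskip
\begin{center}
\begin{tabular}{l|c}
condition on the factors & number of factors\\
\hline
none & $r\ge6$\\
$\sum d_i\ne6$ & $r\ge5$\\
all $d_i\ge2$ and $\sum d_i\ge7$ & $r\ge3$
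\end{tabular}
\end{center}

\end{document}
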